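\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,array}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
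\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title{Hermitian Einstein surfaces with Du Val singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all compact complex surfaces with at worst Du Val singularities that carry a Hermitian, non-Kähler Einstein metric. There are exactly fifteen, and seven of them are not toric.
\end{abstract}

\maketitle

All surfaces below are complex, compact and connected. A surface with Du Val singularities is regarded as an orbifold with isolated singular points, and smoothness of metrics, forms and functions is understood in the orbifold sense.

\section{Introduction}
\label{section:intro}

On a smooth surface, an Einstein metric that is Hermitian is almost always Kähler. LeBrun \cite{LeBrun97,LeBrun12} proved that, up to scaling and isomorphism, there are only two exceptions:

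\smallskip
\begin{center}\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
$K_X^2$ & surface & metric\\
\hline\hline
$8$ & $\PP^2$ blown up in one point & Page \cite{Page}\\
\hline
$7$ & $\PP^2$ blown up in two points & Chen--LeBrun--Weber \cite{CLW}\\
\hline
\end{tabular}
\end{center}
\smallskip

\noindent
Sequences of Einstein $4$-manifolds can converge to orbifolds, and the basic singularities that arise in this way are the Du Val points $\CC^2/\Gamma$ with $\Gamma\subset\mathrm{SU}_2$. We determine what becomes of LeBrun's list when such points are allowed. Let us call an Einstein metric \emph{strictly Hermitian} if it is Hermitian but not Kähler for the given complex structure.

\begin{maintheorem}
A surface $X$ with at worst Du Val singularities carries a strictly Hermitian Einstein metric if and only if it is one of the fifteen del Pezzo surfaces of Final Table in Section~\ref{section:table}. On each of them, this metric is unique up to scaling and automorphisms.
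\end{maintheorem}

We label these surfaces $1^\circ,\ldots,15^\circ$ as in Final Table. The first two are the smooth ones. Inspecting the table, we get

\begin{corollary}
Let $h$ be a strictly Hermitian Einstein metric on a surface $X$ with at worst Du Val singularities.
\begin{enumerate}
\item One has $K_X^2\geqslant 2$, and every singular point of $X$ is of type $\A_n$ with $n\leqslant 5$.
\item If $X$ is one of the surfaces $9^\circ,\ldots,15^\circ$, then the identity component of the group of holomorphic isometries of $h$ is a circle.
\end{enumerate}
\end{corollary}

LeBrun and Ozuch \cite[Theorem~B]{LeBrunOzuch} showed that a singular Hermitian Einstein orbifold of positive scalar curvature is Kähler--Einstein if it is the limit of a sequence of smooth Einstein manifolds that is \emph{admissible} in their sense. This gives

\begin{corollary}
The thirteen Einstein orbifolds $3^\circ,\ldots,15^\circ$ have only singularities of type $\A_n$, but none of them is the limit of an admissible sequence of smooth Einstein manifolds.
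\end{corollary}

Several neighbouring questions have been settled before. Odaka, Spotti and Sun \cite{OSS} described the Du Val del Pezzo surfaces that are Kähler--Einstein. Thus Main Theorem completes the description of Hermitian Einstein surfaces with Du Val singularities and positive scalar curvature. Cable and Süß \cite{CableSuess} determined which Du Val del Pezzo surfaces satisfy the stability condition for Kähler--Ricci solitons. M.~Li \cite{MLi} treated the non-compact Ricci-flat analogue of our problem: the reversed Eguchi--Hanson metric is the only Hermitian non-Kähler ALE instanton whose group at infinity lies in $\mathrm{SU}_2$. Explicit compact Hermitian Einstein orbifolds come from the Bochner-flat metrics on weighted projective planes \cite{Derdzinski,Bryant}, and from the ambitoric metrics of Apostolov, Calderbank and Gauduchon \cite{ACG}. These constructions are confined to toric orbifolds with $b_2\leqslant 2$.

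The starting point of the proof is that a strictly Hermitian Einstein metric makes $X$ a del Pezzo surface with a torus action. Du Val del Pezzo surfaces with such an action are classified \cite{Huggenberger,CableSuess,CheltsovProkhorov}: there are $16$ toric ones and $34$ non-toric types. For each of them, we decide the existence of the metric by computing a few integrals of an algebraic function. No computer calculation is needed.

\begin{remark}
The answer cannot be read off from the degree and the singularities. The quartic del Pezzo surface with one point of type $\A_3$ and five lines is $12^\circ$, while the one with four lines is not in the table. The answer is also more restrictive than the one for Kähler--Ricci solitons. For instance, the quartic and quintic surfaces of type $\A_4$ pass the test of \cite{CableSuess} and fail ours. The only cubic surfaces in the table are
$$
x_3(x_0x_2-x_1^2)=x_0x_1^2\qquad\text{and}\qquad x_3(x_0x_2-x_1^2)=x_0^2x_1.
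$$
\end{remark}

The paper is organized as follows. In Section~\ref{section:Einstein}, we put the Einstein equation in a normal form. In Section~\ref{section:solitons}, we convert it to a Monge--Ampère equation, which gives a numerical test for existence and also gives uniqueness. We carry out the classification in Section~\ref{section:toric} for toric surfaces, and in Section~\ref{section:non-toric} for non-toric ones. Section~\ref{section:table} contains Final Table. In Appendix~\ref{section:appendix}, we check that weak solutions of our Monge--Ampère equation are smooth.

\subsection*{Notations}
\begin{itemize}
\item $J$ is the complex structure and $d^c\varphi=-d\varphi\circ J$, so that $dd^c=2\ddb$.
\item For a Kähler metric $g$, we write $\omega=g(J\cdot,\cdot)$ for its Kähler form, $\rho$ for its Ricci form, $R$ for its scalar curvature, and $\Delta=\tr\nabla^2$.
\item A \emph{Killing potential} is a real function $s$ with $J$-invariant Hessian. Then $V=\nabla s$ is real holomorphic, $U=JV$ is a Killing field, and $\iota_U\omega=-ds$.
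\item If a volume form $\Omega$ has density $e^w$ in holomorphic coordinates, then $\Ric\Omega=-\ddb w$. If $V$ is real holomorphic and $\Omega$ is invariant under $U=JV$, then $\iota_U\Ric\Omega=\frac12d(\dv_\Omega V)$.
\item For $s>0$, we put
$$
\sigma(s)=s^2-\frac1s,\qquad y(s)=s^2\sigma'(s)=1+2s^3.
$$
The increasing function $S\colon\RR\to(0,\infty)$ is the inverse of $\sigma$, and
$$
v(x)=\frac{S(x)^4}{\big(1+2S(x)^3\big)^3}.
$$
Direct differentiation gives
\begin{equation}
\label{eq:S}
S'=\frac{S^2}{y(S)},\qquad S''=-2xv,\qquad \Big(\frac1S\Big)'=-\frac1{y(S)},\qquad \Big(\frac1S\Big)''=6v.
\end{equation}
\item $u_+=\max(u,0)$, and $\BB_n$ is a Borel subgroup of $\mathrm{PGL}_n(\CC)$.
\end{itemize}

\section{Hermitian Einstein metrics}
\label{section:Einstein}

Let $X$ be a surface with at worst Du Val singularities. The following is the orbifold version of \cite[Proposition~1]{LeBrun97}.

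\begin{lemma}
\label{lemma:conformally-Kahler}
Every strictly Hermitian Einstein metric on $X$ has the form $h=s^{-2}g$, where $g$ is Kähler and $s>0$ is a non-constant Killing potential.
\end{lemma}

\begin{proof}
We use the local results of \cite{Derdzinski,AG}, see also \cite[\S2]{LeBrun97}. The self-dual Weyl tensor $W^+$ of a Hermitian Einstein metric vanishes either everywhere or nowhere, and in the second case $|W^+|^{2/3}h$ is Kähler for $J$.

Suppose that $W^+=0$, and let $\vartheta\ne0$ be the Lee form of $h$. Then $d\vartheta$ is anti-self-dual, and the scalar curvature of $h$ equals $\frac32|\vartheta|^2+3d^*\vartheta$ (see \cite{Boyer,AG}). By Stokes' theorem, $d\vartheta=0$ and the Einstein constant is positive. Then $b_1(X)=0$ by Bochner's formula, so that $\vartheta$ is exact. Thus $h$ is conformal to a Kähler metric, which is scalar-flat because $W^+=0$. This is impossible, since $h$ has positive scalar curvature.

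Hence $h=s^{-2}g$ with $g$ Kähler, and $s$ is not constant because $h$ is not Kähler. The formula
\begin{equation}
\label{eq:conformal}
\Ric_h=\Ric_g+\frac2s\nabla^2s+\Big(\frac{\Delta s}{s}-\frac{3|ds|^2}{s^2}\Big)g
\end{equation}
shows that $\nabla^2s$ is $J$-invariant.
\end{proof}

\begin{definition}
\label{definition:pair}
Let $g$ be a Kähler metric with a non-constant Killing potential $s>0$. Put $V=\nabla s$, $Q=|ds|^2$ and $\Omega=\omega^2/s^2$. We say that $(g,s)$ is an \emph{Einstein pair} if
\begin{equation}
\label{eq:pair}
s^2\Ric\Omega+ds\wedge d^cs=\big(y(s)+Q\big)\omega,\qquad \dv_\Omega V=-2\sigma(s).
\end{equation}
\end{definition}

\begin{lemma}
\label{lemma:pair}
Up to scaling, the strictly Hermitian Einstein metrics on $X$ are exactly the metrics $s^{-2}g$, where $(g,s)$ is an Einstein pair. For such a pair, one has $R=12s$, and $s^{-2}g$ has Einstein constant $3$.
\end{lemma}

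\begin{proof}
Let $g$ be Kähler, let $s>0$ be a non-constant Killing potential, and let $h=s^{-2}g$. Put
$$
m=-\tfrac12\dv_\Omega V=-\tfrac12\Delta s+Q/s.
$$
Since $\Ric\Omega=\rho+dd^c\log s$, it follows from \eqref{eq:conformal} that $\Ric_h=\lambda h$ if and only if
\begin{equation}
\label{eq:lambda}
s^2\Ric\Omega+ds\wedge d^cs=(\lambda+2sm+Q)\omega.
\end{equation}
For $\lambda=3$ and $m=\sigma(s)$, this is \eqref{eq:pair}. Hence Einstein pairs give Einstein metrics. The trace of \eqref{eq:conformal} reads $4\lambda=s^2R-12sm$, which gives $R=12s$.

Conversely, suppose that \eqref{eq:lambda} holds. Contracting it with $JV$, we get $s^2dm=(\lambda+2sm)ds$, so that
$$
sm=cs^3-\lambda/3
$$
for a constant $c$. The Hessian of $s$ does not vanish at a critical point, because a Killing field is determined by its $1$-jet. Therefore $m>0$ at a maximum of $s$, and $m<0$ at a minimum. This gives $c>0$ and $\lambda>0$. Now replace $(g,s)$ by $(\alpha g,\beta s)$, where $\alpha\beta=c$ and $3\alpha=\lambda\beta^2$. The new pair has $m=\sigma(s)$ and $\lambda=3$.
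\end{proof}

Let $(g,s)$ be an Einstein pair. Since $ds\wedge d^cs\leqslant Q\omega$, the form $\Ric\Omega$ is positive, as was observed in \cite{LeBrun97}. Hence $X$ is a del Pezzo surface. The metric $g$ is extremal, because $R=12s$. By Calabi's theorem \cite{Calabi}, whose proof applies to orbifolds, $g$ is invariant under a maximal compact subgroup of $\Aut^0(X)$. The field $JV$ is central in its Lie algebra. Thus we have

\begin{corollary}
\label{corollary:torus}
Suppose that $X$ has an Einstein pair. Then $X$ is a del Pezzo surface, and a maximal torus $T\subset\Aut(X)$ is non-trivial. Up to an automorphism, every Einstein pair is invariant under the compact form $T_c$ of $T$, and $JV\in\operatorname{Lie}T_c$.
\end{corollary}

For smooth surfaces, the following inequality goes back to \cite{LeBrun12}.

\begin{lemma}
\label{lemma:comparison}
Let $(g,s)$ be a $T_c$-invariant Einstein pair, and let $g'$ be a $T_c$-invariant Kähler metric in any Kähler class. Scale $g'$ so that $V$ is the $g'$-gradient of a function $s'$ with the same range as $s$. Then
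$$
\int_X R'^2\,\vol_{g'}-\int_X(R'-12s')^2\,\vol_{g'}\geqslant\int_X R^2\,\vol_g.
$$
\end{lemma}

\begin{proof}
Put $m'=-\frac12\Delta_{g'}s'$ and $\psi(x,z)=\frac12xz^2+z-\frac14z^4$. The forms $m'+\rho'$ and $s'+\omega'$ are closed under $d+\iota_{JV}$. Since $m'$ has mean value zero, we have
$$
\int_X\psi(m'+\rho',s'+\omega')=\int_X\Big(\frac{s'R'}2-3s'^2\Big)\vol_{g'}=\frac1{48}\int_X\Big(R'^2-(R'-12s')^2\Big)\vol_{g'}.
$$
Compute the left hand side by localization at the zeros of $V$, and compare it with the same expression for $(g,s)$. At a zero of $V$, the value of $m'$ does not depend on the metric, so that it equals $\sigma(s)$. Observe also that the function $z\mapsto\psi(\sigma(s),z)$ attains its maximum on $(0,\infty)$ at $z=s$.

The zero set of $V$ consists of the minimum set of $s$, the maximum set of $s$, and isolated saddle points. They play the same roles for $s'$. On the first two sets, we have $s'=s$ and $\partial_z\psi=0$. Hence their contributions are the same for both metrics: if such a set is a curve, then its area enters with the coefficient $\partial_z\psi$, and the other terms do not depend on the metric. A saddle point $p$ with weights $w_1,w_2$ and local group $\Gamma$ contributes
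$$
\frac{4\pi^2\,\psi\big(\sigma(s(p)),s'(p)\big)}{|\Gamma|\,w_1w_2}.
$$
Since $w_1w_2<0$ and $s'(p)>0$, this is at least the contribution of $p$ for $(g,s)$.
\end{proof}

\begin{corollary}
\label{corollary:KE}
If $X$ has a $T_c$-invariant Kähler--Einstein metric, then it has no Einstein pair.
\end{corollary}

\begin{proof}
Every Kähler metric satisfies $\int R^2\vol\geqslant32\pi^2K_X^2$, and equality holds exactly for Einstein ones. The metric in an Einstein pair has non-constant scalar curvature. Now apply Lemma~\ref{lemma:comparison}.
\end{proof}

\section{Weighted solitons}
\label{section:solitons}

To test the surfaces one by one, we pass to the weighted solitons of \cite{BWN,HanLi}. The idea of encoding another geometric structure by a weight is taken from \cite{AC,AJL}, where it is applied to Sasaki--Einstein metrics. Local reductions of the Hermitian Einstein condition to a scalar equation of Toda type appear in \cite{Tod,LiLiu}.

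\begin{definition}
A \emph{soliton} is a Kähler form $\wt\omega$ with a Killing potential $\mu$ such that the volume form $\wt\Omega=v(\mu)\wt\omega^2$ and the gradient $\wt V$ of $\mu$ satisfy
$$
\Ric\wt\Omega=\wt\omega,\qquad \dv_{\wt\Omega}\wt V=-2\mu.
$$
\end{definition}

We need two lemmas. The first is a gradient estimate in the spirit of \cite{Modica}.

\begin{lemma}
\label{lemma:gradient}
Every soliton satisfies $v(\mu)|d\mu|^2<S'(\mu)$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is not constant. Put $\Theta=v(\mu)|d\mu|^2-S'(\mu)$, and consider the endomorphism $B=\nabla^2\mu-\frac12(\Delta\mu)\mathrm{Id}$. Since $v\Delta\mu+v'|d\mu|^2=-2\mu v=S''$, we have
$$
\nabla\Theta=v\big(\nabla|d\mu|^2-(\Delta\mu)\wt V\big)=2vB\wt V.
$$
A Killing potential satisfies $\Ric(\wt V,\cdot)=-\frac12d\Delta\mu$, so that $\dv B=0$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $\nabla^2\mu$, each of multiplicity two. The eigenvalues of $B$ are $-\lambda_2,-\lambda_1$. Therefore
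$$
\big|\dv\big(v^{-1}\nabla\Theta\big)\big|=8|\lambda_1\lambda_2|\leqslant C\,|\nabla\Theta|/|\wt V|
$$
on the connected dense open set $\{\wt V\ne0\}$, where $C$ is a constant. If $\Theta$ attains its maximum in this set, then it is constant by the strong maximum principle. So in any case the maximum is attained at a zero of $\wt V$, where $\Theta=-S'(\mu)<0$.
\end{proof}

The second is a partial Legendre transform. Let $V\ne0$ be the gradient of a Killing potential, and let $U=JV$. Let $s>0$ be a $U$-invariant function such that $Vs>0$ on $X^\circ=\{V\ne0\}$. Then
$$
TX^\circ=\langle V,U\rangle\oplus\HH,\qquad\text{where}\quad \HH=\ker ds\cap\ker d^cs.
$$
Denote by $\theta$ the $1$-form on $X^\circ$ that vanishes on $V$ and $\HH$ and satisfies $\theta(U)=1$. Thus $d^cs=(Vs)\theta$.

\begin{lemma}
\label{lemma:Legendre}
Let $\Omega$ be a $U$-invariant volume form with $\dv_\Omega V=-2\sigma(s)$. Let $\epsilon=\pm1$, and suppose that $a=1+\epsilon Vs/y(s)$ is positive on $X$. Then there is a diffeomorphism $\Psi$ of $X$ preserving $U$ such that $J'=\Psi^*J$ has the following properties.
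\begin{enumerate}
\item It coincides with $J$ on $\HH$ and at the zeros of $V$, and $J'U=-V/a$.
\item The volume form $\Omega'=a\,(s^2/y(s))^{\epsilon}\,\Omega$ satisfies
$$
\Ric_{J'}\Omega'=\Ric_J\Omega,\qquad \dv_{\Omega'}(V/a)=-2\sigma(s).
$$
\end{enumerate}
Moreover, $\Psi$ commutes with all automorphisms that preserve $V$ and $s$.
\end{lemma}

\begin{proof}
Let $F$ be a primitive of $\epsilon/y$, and let $\Psi(x)$ be the image of $x$ under the flow of $V$ at time $F(s(x))$. The differential of $\Psi$ at $x$ is the composition of $\mathrm{Id}+F'(s)\,ds\otimes V$, whose determinant is $a$, with a complex linear isomorphism. The map $\Psi$ fixes the zeros of $V$, and acts on every other trajectory of $V$ by an increasing bijection. So it is a diffeomorphism that satisfies (1) and the last assertion.

It is enough to check (2) on $X^\circ$. Choose local holomorphic coordinates $(z,r+i\phi)$ with $V=\partial_r$ and $U=\partial_\phi$. Let $e^w$ be the density of $\Omega$. Then $w_\phi=0$ and $w_r=-2\sigma(s)$. Put $r'=r+F(s)$. Then $(z,r'+i\phi)$ are $J'$-holomorphic coordinates, and $\partial r'/\partial r=a$. In these coordinates, the density of $\Omega'$ is $e^{w'}$, where $w'=w+\epsilon\log(s^2/y)$. The derivative of $\log(s^2/y)$ is $-2\sigma/y$, so that
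$$
dw'=dw-2\sigma(s)\,dF(s)=w_z\,dz+w_{\bar z}\,d\bar z+w_r\,dr'.
$$
Thus $w'$ has the same partial derivatives in the new coordinates as $w$ has in the old ones. This gives the formula for the divergence. It also gives $d^c_{J'}w'=d^c_Jw$, so that the Ricci forms coincide.
\end{proof}

\begin{proposition}
\label{proposition:pair-soliton}
Let $V$ be a non-zero vector field with $JV\in\operatorname{Lie}T_c$. Then $X$ has a $T_c$-invariant Einstein pair with gradient field $V$ if and only if it has a $T_c$-invariant soliton with gradient field $V$. The soliton determines the pair up to isomorphism.
\end{proposition}

\begin{proof}
Let $(g,s)$ be an Einstein pair, and put $\wt\omega=\Ric\Omega$. On $X^\circ$, the equation \eqref{eq:pair} says that
\begin{equation}
\label{eq:splitting}
\omega=ds\wedge\theta+\omega_\HH,\qquad \wt\omega=\sigma'(s)\,ds\wedge\theta+\kappa\,\omega_\HH,\qquad \kappa=\frac{y+Q}{s^2},
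\end{equation}
where $\omega_\HH$ has kernel $\langle V,U\rangle$. Apply Lemma~\ref{lemma:Legendre} with $\epsilon=1$, so that $a=1+Q/y$. By \eqref{eq:splitting}, the closed form $\wt\omega$ is Kähler for $J'$, the function $\mu=\sigma(s)$ has gradient $V/a$, and $\wt\omega^2=ay^2s^{-4}\omega^2$. Hence
$$
\Omega'=\frac{a}{y}\,\omega^2=v(\mu)\,\wt\omega^2.
$$
So $(\wt\omega,\mu)$ is a soliton on $(X,J')$, and $\Psi$ carries it to a soliton on $(X,J)$ with gradient field $V$.

Let us invert this construction. Start with a soliton $(\wt\omega,\mu)$, and put $s=S(\mu)$. By \eqref{eq:S} and Lemma~\ref{lemma:gradient}, we have
$$
\wt a:=1-\frac{\wt Vs}{y}=1-\frac{v(\mu)|d\mu|^2}{S'(\mu)}>0.
$$
Apply Lemma~\ref{lemma:Legendre} to $\wt V$ and $\wt\Omega$ with $\epsilon=-1$. Denote the resulting complex structure and volume form by $J$ and $\Omega$. Put $V=\wt V/\wt a$ and $Q=Vs$, so that $1/\wt a=1+Q/y$. Then $\Ric\Omega=\wt\omega$ and $\dv_\Omega V=-2\sigma(s)$. Define a smooth $2$-form $\omega$ by the first equation in \eqref{eq:pair}. Then \eqref{eq:splitting} holds, $\omega$ is a positive $(1,1)$-form, $\iota_U\omega=-ds$ and $\omega^2=s^2\Omega$.

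It remains to show that $\omega$ is closed. The $3$-forms $d\omega_\HH$ and $ds\wedge d\theta$ are annihilated by $\iota_U$, so that
$$
d\omega_\HH=c_1\,ds\wedge\omega_\HH,\qquad ds\wedge d\theta=c_2\,ds\wedge\omega_\HH
$$
for some functions $c_1$ and $c_2$ on $X^\circ$. Denote the derivative along $V/Q$ by a dot. The equations $\dv_\Omega V=-2\sigma$ and $d\wt\omega=0$ become
$$
\dot Q+c_1Q-2Q/s=-2\sigma,\qquad \dot\kappa+c_1\kappa=c_2\sigma'.
$$
Since $\kappa=\sigma'+Q/s^2$ and $\sigma''=2\sigma/s^2$, the first of them gives $\dot\kappa=-c_1Q/s^2$. Then the second gives $c_1=c_2$, which means that $d\omega=0$. Thus we have an Einstein pair. The two constructions do not change $s$, $U$, $\HH$ and $\wt\omega$, and they rescale the gradient field by reciprocal factors, so they are mutually inverse.
\end{proof}

From now on, $X$ is a Du Val del Pezzo surface with a non-trivial maximal torus $T\subset\Aut(X)$. Let $P$ be the moment polytope of $-K_X$ for the canonical linearization, and let $\xi\in\operatorname{Lie}T_c$. A $T_c$-invariant soliton whose potential is the $\xi$-component of the moment map will be called a \emph{$\xi$-soliton}. This is a weighted soliton in the sense of \cite{BWN,HanLi} for the positive weight $v(\langle\xi,x\rangle)$ on $P$. These papers deal with weak solutions, which are smooth by Lemma~\ref{lemma:regularity}.

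\begin{theorem}[{\cite{BWN}, \cite[Theorem~1.7]{HanLi}, see also \cite[\S1]{CLi}}]
\label{theorem:HanLi}
A $\xi$-soliton exists if and only if $X$ is $T$-uniformly Ding stable for the weight $v(\langle\xi,x\rangle)$, and this can be checked on $T$-equivariant special test configurations. A $\xi$-soliton is unique up to the action of $T$.
\end{theorem}

Here stability means that the weighted barycenter of the Duistermaat--Heckman measure is $0$, and that the weighted Ding invariant is bounded below by a positive multiple of the $J$-norm reduced modulo $T$. For a special test configuration, the Ding invariant is the weighted Futaki invariant of the central fiber.

\begin{corollary}
\label{corollary:uniqueness}
Up to automorphisms, $X$ has at most one Einstein pair.
\end{corollary}

\begin{proof}
Let $(g,s)$ and $(\hat g,\hat s)$ be $T_c$-invariant Einstein pairs with gradient fields $V$ and $\hat V$. The integral $\int R^2\vol$ is scale invariant. Applying Lemma~\ref{lemma:comparison} in both directions, we get $R'=12s'$ for a multiple $g'=c\hat g$. Since $R'=12\hat s/c$, we have $\hat s=cs'$ and $\hat V=c^2V$. At a maximum of $s$, the second equation in \eqref{eq:pair} now gives $\sigma(cs)=c^2\sigma(s)$, so that $c=1$. Hence $\hat V=V$, and we conclude by Theorem~\ref{theorem:HanLi} and Proposition~\ref{proposition:pair-soliton}.
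\end{proof}

To prove Main Theorem, it remains to find the surfaces that have a $\xi$-soliton for some $\xi\ne0$.

\section{The proof of Main Theorem: toric surfaces}
\label{section:toric}

Let $X$ be toric. Then $P$ is a reflexive polygon, and all $T$-equivariant special test configurations are products. By Theorem~\ref{theorem:HanLi} (cf.~\cite{BermanBerndtsson}) and \eqref{eq:S}, a $\xi$-soliton exists if and only if $\xi$ is a critical point of the function
$$
Z(\xi)=\int_P\frac{dx}{1+2S(\langle\xi,x\rangle)^3},\qquad\text{whose gradient is}\quad -6\int_Px\,v\big(\langle\xi,x\rangle\big)\,dx.
$$

We first record a computation that will be used in both this section and the next one. Let $f\geqslant0$ be a piecewise linear function on a segment, extended by zero to $\RR$, and let $f''$ be its second derivative as a distribution. By \eqref{eq:S}, we have
\begin{equation}
\label{eq:GN}
\begin{aligned}
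G_f(t)&:=\big\langle f'',S(tu)\big\rangle=-2t^3\int u\,v(tu)f(u)\,du,\\
N_f(t)&:=\big\langle f'',1/S(tu)\big\rangle=6t^2\int v(tu)f(u)\,du.
\end{aligned}
\end{equation}
For $u_1<u_2\leqslant u_3$, the \emph{tent} $(u_1,u_2,u_3)$ is the function that grows linearly from $0$ to $1$ on $[u_1,u_2]$, decreases linearly to $0$ on $[u_2,u_3]$ if $u_2<u_3$, and vanishes elsewhere.

\begin{lemma}
\label{lemma:tent}
If $f$ is the tent $(u_1,u_2,u_3)$ and $t\ne0$, then $G_f(t)$ has the same sign as
$$
1-S(tu_1)S(tu_2)S(tu_3).
$$
\end{lemma}

\begin{proof}
Put $s_i=S(tu_i)$. The number $G_f(t)$ is a positive multiple of the second divided difference of $S$ at the points $tu_i$. Since $S$ is inverse to the increasing function $\sigma$, it is a negative multiple of the second divided difference of $\sigma$ at the points $s_i$. The latter equals $1-1/(s_1s_2s_3)$.
\end{proof}

There are $16$ toric Du Val del Pezzo surfaces (see \cite[Big Table]{CheltsovProkhorov}). The barycenter of $P$ is the origin for exactly five of them: $\PP^2$, $\PP^1\times\PP^1$, the smooth sextic, the quartic of type $4\A_1$ and the cubic of type $3\A_2$. These five have a $0$-soliton, which is a Kähler--Einstein metric. So they are excluded by Corollary~\ref{corollary:KE}. Three more are excluded by the following lemma (cf.~\cite{Bryant}).

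\begin{lemma}
\label{lemma:triangles}
The surfaces $\PP(1,1,2)$, $\PP(1,2,3)$ and the quartic of type $\A_32\A_1$ have no Einstein pairs.
\end{lemma}

\begin{proof}
Here $P$ is a triangle, and the lattice lengths $(l_1,l_2,l_3)$ of its sides are $(2,2,4)$, $(1,2,3)$ and $(1,1,2)$, respectively. Suppose that $(g,s)$ is an invariant Einstein pair. Its moment polygon is homothetic to $P$, so that $R=12s$ can be viewed as a positive affine function on $P$. Let $R_i$ be its value at the vertex opposite to the $i$-th side. For every affine function $\ell$, the integral $\int_PR\ell\,dx$ is a fixed positive multiple of the integral of $\ell$ over $\partial P$ with respect to lattice length \cite{Donaldson,ACG}. Taking the barycentric coordinates for $\ell$, we get
$$
2R_i+R_j+R_k=2c\,(l_j+l_k)
$$
for $\{i,j,k\}=\{1,2,3\}$ and a constant $c$. Then $R_3=c\,(l_1+l_2-l_3)=0$, which is a contradiction.
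\end{proof}

\begin{proposition}
\label{proposition:toric}
Main Theorem holds for toric surfaces.
\end{proposition}

\begin{proof}
The eight remaining surfaces are $1^\circ,\ldots,8^\circ$. For each of them, the origin is not a critical point of $Z$, so it is enough to show that $Z$ attains its infimum. Consider the centrally symmetric polygons with the following vertices:
$$
C_1\colon\ \pm(1,0),\pm(0,1),\pm(-1,1);\qquad C_2\colon\ \pm(1,0),\pm(-1,1);\qquad C_3\colon\ \pm(1,0),\pm\big(-1,\tfrac23\big).
$$
The polygon $P$ contains one of them, as the next table shows. We write $|\cdot|$ for the area.

\smallskip
\begin{center}\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|c|c|c|}
\hline
 & vertices of $P$ & $|P|/3$ & $C\subset P$ & $|C|/2$\\
\hline\hline
$1^\circ$ & $(-1,2),(-1,0),(0,-1),(2,-1)$ & $4/3$ & $C_1$ & $3/2$\\
\hline
$2^\circ$ & $(-1,2),(-1,0),(0,-1),(1,-1),(1,0)$ & $7/6$ & $C_1$ & $3/2$\\
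\hline
$3^\circ$ & $(-1,1),(-1,0),(0,-1),(3,-1)$ & $7/6$ & $C_2$ & $1$\\
\hline
$4^\circ$ & $(-1,1),(-1,0),(0,-1),(2,-1),(1,0)$ & $1$ & $C_2$ & $1$\\
\hline
$5^\circ$ & $(-1,1),(-1,0),(1,-1),(3,-1)$ & $1$ & $C_2$ & $1$\\
\hline
$6^\circ$ & $(-1,1),(-1,0),(1,-1),(2,-1),(1,0)$ & $5/6$ & $C_2$ & $1$\\
\hline
$7^\circ$ & $(-1,1),(-1,0),(2,-1),(3,-1)$ & $5/6$ & $C_3$ & $2/3$\\
\hline
$8^\circ$ & $(-1,1),(-1,0),(2,-1),(1,0)$ & $2/3$ & $C_3$ & $2/3$\\
\hline
\end{tabular}
\end{center}
\smallskip

If $|\xi|\to\infty$ and $\xi/|\xi|\to\eta$, then $Z(\xi)$ tends to $|P\cap\{\langle\eta,x\rangle<0\}|\geqslant|C|/2$. Thus we only have to find a point where $Z<|C|/2$. We have $Z(0)=|P|/3$, and $Z$ takes smaller values near the origin. This settles all cases except $3^\circ$ and $7^\circ$.

In these two cases, take $u=\langle\eta,x\rangle$ to be $-x_2$ and $x_1+\frac32x_2$, respectively. Then $|P\cap\{u<0\}|=|C|/2$, so that $Z(t\eta)\to|C|/2$ as $t\to+\infty$. Let $f(u)\,du$ be the push-forward of the Lebesgue measure on $P$. Since
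$$
\frac{d}{dt}Z(t\eta)=3t^{-3}G_f(t),
$$
it is enough to check that $G_f(t)>0$ for large $t$. Note that $S(t)\sim\sqrt t$, $tS'(t)\sim\frac12\sqrt t$ and $S(-t)\sim1/t$ as $t\to+\infty$.

In the case $3^\circ$, we have $f=2+2u-u_+$ on $[-1,1]$, so that
$$
G_f(t)=2S(-t)-1-S(t)+3tS'(t)\sim\tfrac12\sqrt t.
$$
In the case $7^\circ$, the function $f$ is a multiple of the tent $(-1,\frac12,\frac32)$. The product $S(-t)S(t/2)S(3t/2)$ tends to $\sqrt3/2<1$, and we apply Lemma~\ref{lemma:tent}.
\end{proof}

\section{Non-toric surfaces}
\label{section:non-toric}

Now let $T\cong\Gm$. We write $t\in\RR$ in place of $\xi$. The goal of this section is

\begin{proposition}
\label{proposition:non-toric}
Main Theorem holds for non-toric surfaces.
\end{proposition}

We use the description of $X$ given in \cite[\S2]{CableSuess}. It consists of the segment $P$ and concave piecewise linear functions $\Phi_p\colon P\to\RR$ indexed by $p\in\PP^1$, almost all of them zero. The Duistermaat--Heckman density is
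$$
f=2+\sum_p\Phi_p.
$$
A point $p$ is \emph{admissible} if $\Phi_q(0)\notin\ZZ$ for at most one $q\ne p$. Denote by $\EE$ the mean value for the probability measure proportional to $v(tu)f(u)\,du$, and put
$$
I_p=\EE\Big(\Phi_p-\sum_{q\ne p}\Phi_q\Big).
$$
We say that $t\ne0$ is \emph{balanced} if $\EE u=0$, or equivalently if $G_f(t)=0$.

\begin{lemma}
\label{lemma:criterion}
Let $t\ne0$. If a $t$-soliton exists, then $t$ is balanced and $I_p\geqslant0$ for all admissible $p$. If $t$ is balanced and $I_p>0$ for all admissible $p$, then a $t$-soliton exists.
\end{lemma}

\begin{proof}
By \cite[Theorem~4.3]{IltenSuess} (see \cite[\S2]{CableSuess}), the non-product $T$-equivariant special test configurations correspond to the admissible points, up to base change and twisting by $T$. The central fiber for the point $p$ is the toric surface with the polygon
$$
\Big\{(u,z)\ \Big|\ u\in P,\ \ -1-\sum_{q\ne p}\Phi_q(u)\leqslant z\leqslant1+\Phi_p(u)\Big\}.
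$$
Its weighted Futaki invariant is the mean value of $z$ for the measure $v(tu)\,du\,dz$, which equals $I_p/2$. If $t$ is balanced, then both this invariant and the reduced $J$-norm are unchanged by twisting, and both are multiplied by the degree of a base change. They depend only on the polygon, and only finitely many polygons occur. So positivity of all $I_p$ implies uniform stability. Now apply Theorem~\ref{theorem:HanLi}.
\end{proof}

The $34$ possibilities for $(P,\Phi)$ are listed in \cite[Table~1]{CableSuess}, and we refer to them by their row numbers. They correspond to the entries of \cite[Big Table]{CheltsovProkhorov} whose automorphism group has rank one. In every row, one has $P=[-1,n]$ with $n\geqslant1$, the function $f$ is linear on $[-1,0]$, and $f(-1)=0$. Being concave, $f$ is therefore a positive linear combination of tents $(-1,\gamma,n)$ with $0\leqslant\gamma\leqslant n$. We split the rows into three groups.
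\begin{enumerate}
\item[(a)] In rows $1$, $5$, $10$, $16$, $18$, $25$, $27$, the function $f$ is a multiple of the tent $(-1,0,1)$.
\item[(b)] In rows $2$, $3$, $4$, $7$, $8$, $9$, $11$, $12$, $14$, $17$, $19$, $21$, $23$, the function $f$ is linear on $[-1,1]$, so that only tents with $\gamma\geqslant1$ occur.
\item[(c)] The remaining $14$ rows are displayed below.
\end{enumerate}

\begin{lemma}
\label{lemma:ab}
Every balanced $t$ is positive. In the groups \textup{(a)} and \textup{(b)}, no $t$ is balanced.
\end{lemma}

\begin{proof}
Put $s=S(t)$, so that $-t=s^{-1}-s^2$. If $t\ne0$, then $-t<s^{-2}-s=\sigma(s^{-1})$. If $t>0$, then $s>1$ and $-t>s^{-4}-s^2=\sigma(s^{-2})$. Hence
$$
S(-t)S(t)<1\quad\text{for}\ t\ne0,\qquad\qquad S(-t)S(t)^2>1\quad\text{for}\ t>0.
$$
Now we use Lemma~\ref{lemma:tent}. For $t<0$, we have $S(-t)S(\gamma t)S(nt)\leqslant S(-t)S(t)<1$, so that $G_f(t)>0$ in every row. For $t>0$, the first inequality gives $G_f(t)>0$ in the group (a), and the second gives $G_f(t)<0$ in the group (b).
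\end{proof}

In the group (c), the function $\Phi_p$ is non-zero for three points $p_1,p_2,p_3$. Let $\delta_i$ be the function that differs from $-\Phi_{p_i}$ by a multiple of $u$ and is constant on $[-1,0]$. Then
$$
f=2+ku-\delta_1-\delta_2-\delta_3,\qquad\text{where}\quad k=f(0)=2-\delta_1(0)-\delta_2(0)-\delta_3(0).
$$
If $t$ is balanced, then $I_{p_3}=\EE(\delta_1+\delta_2-\delta_3)$, and similarly for $p_1$ and $p_2$. For any other point $p$, we have $I_p=\EE(\delta_1+\delta_2+\delta_3)$. We can number the points so that $\delta_1=u_+$, and the other data are as follows.\footnote{In the arXiv version of \cite[Table~1]{CableSuess}, the third function in row $31$ is misprinted. It should be $\min\{-u,\frac{-u-1}2\}$, which gives a graph with integral vertices and $K_X^2=5$.}

\smallskip
\begin{center}\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
row & $K_X^2$ & singularities & $n$ & $\delta_2$ & $\delta_3$ & Final Table\\
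\hline\hline
$34$ & $6$ & $\A_1$ & $2$ & $u_+$ & $u_+$ & $9^\circ$\\
\hline
$32$ & $5$ & $\A_1$ & $1$ & $u_+$ & $u_+$ & $10^\circ$\\
\hline
$30$ & $5$ & $\A_3$ & $3$ & $\frac12$ & $\frac12+\frac12(u-1)_+$ & $11^\circ$\\
\hline
$26$ & $4$ & $\A_3$ & $2$ & $\frac12+\frac12(u-1)_+$ & $\frac12+\frac12(u-1)_+$ & $12^\circ$\\
\hline
$20$ & $3$ & $\A_32\A_1$ & $1$ & $\frac12$ & $\frac12$ & $13^\circ$\\
\hline
$15$ & $3$ & $\A_4\A_1$ & $2$ & $\frac12+\frac12(u-1)_+$ & $\frac23$ & $14^\circ$\\
\hline
$6$ & $2$ & $\A_5\A_2$ & $2$ & $\frac23$ & $\frac23$ & $15^\circ$\\
\hline\hline
$33$ & $6$ & $\A_2$ & $3$ & $u_+$ & $\frac12$ & ---\\
\hline
$31$ & $5$ & $\A_2$ & $2$ & $u_+$ & $\frac12+\frac12(u-1)_+$ & ---\\
\hline
$28$ & $4$ & $\A_2\A_1$ & $1$ & $u_+$ & $\frac12$ & ---\\
\hline
$22$ & $4$ & $\A_3\A_1$ & $2$ & $u_+$ & $\frac23$ & ---\\
\hline
$13$ & $3$ & $\A_5\A_1$ & $3$ & $\frac12$ & $\frac34$ & ---\\
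\hline
$29$ & $5$ & $\A_4$ & $5$ & $\frac12$ & $\frac23$ & ---\\
\hline
$24$ & $4$ & $\A_4$ & $3$ & $\frac12$ & $\frac23+\frac13(u-2)_+$ & ---\\
\hline
\end{tabular}
\end{center}
\smallskip

The signs of the numbers $I_p$ are governed by $\EE u_+$, which we estimate by comparing $f$ with a tent. For $t>0$, put $b=1/S(-t)>1$. Then
$$
t=b-b^{-2}\qquad\text{and}\qquad S(bt)=b.
$$
Let $\tau_b$ be the tent $(-1,0,b)$. By Lemma~\ref{lemma:tent}, we have
\begin{equation}
\label{eq:tau}
G_{\tau_b}(t)=0.
\end{equation}

\begin{lemma}
\label{lemma:mean}
If $t$ is balanced, then $b\geqslant n$ and
$$
\EE u_+=\frac{k(b-1)^2}{(b^2+b+1)N_f(t)}\leqslant\frac{b^2}{(b+1)(b^2+b+1)}.
$$
In particular, $\EE u_+<\frac14$. If $b\geqslant\frac{10}3$, then $\EE u_+<\frac16$.
\end{lemma}

\begin{proof}
Since $\EE u=0$, we have $\EE u_+=\EE(-u)_+$. On $[-1,0]$, we have $f=k(1+u)$. Using \eqref{eq:S} and $S'(0)=\frac13$, we get
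$$
6t^2\int_{-1}^0|u|\,v(tu)f\,du=3kt\int_{-1}^0S''(tu)(1+u)\,du=\frac{3k}t\Big(\frac t3-1+\frac1b\Big)=\frac{k(b-1)^2}{b^2+b+1}.
$$
This proves the required equality.

Put $D=f-k\tau_b$. Then $D=0$ for $u\leqslant0$, and $\int uv(tu)D\,du=0$ by \eqref{eq:tau}. If $b\leqslant n$, then $D\geqslant0$ by concavity of $f$, so that $D=0$ and $b=n$. Suppose that $b>n$. Then $D$ is concave on $[0,n]$, negative on $(n,b)$, and zero for $u\geqslant b$. It must take positive values, so there is $u_0>0$ such that $(u_0-u)D\geqslant0$. Integrating against $v(tu)$, we get $\int v(tu)D\,du\geqslant0$. Thus in both cases
$$
N_f(t)\geqslant kN_{\tau_b}(t)=k\Big(b-1-\frac1b+\frac1{b^2}\Big)=\frac{k(b-1)^2(b+1)}{b^2},
$$
which proves the required inequality. The last two assertions follow from
\begin{align*}
(b+1)(b^2+b+1)-4b^2&=b(b-1)^2+b+1,\\
(b+1)(b^2+b+1)-6b^2&=(b-1)(b^2-3b-1).\qedhere
\end{align*}
\end{proof}

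\begin{lemma}
\label{lemma:unstable}
The surfaces in rows $33$, $31$, $28$, $22$, $13$, $29$, $24$ have no $t$-soliton with $t\ne0$.
\end{lemma}

\begin{proof}
Let $t$ be balanced. The point $p_3$ is admissible, and we claim that $I_{p_3}<0$. In rows $33$, $31$, $28$, $22$, we have $I_{p_3}\leqslant2\EE u_+-\frac12$, and in row $13$ we have $I_{p_3}=\EE u_+-\frac14$. These numbers are negative by Lemma~\ref{lemma:mean}.

In rows $29$ and $24$, we have $I_{p_3}\leqslant\EE u_+-\frac16$, so it is enough to show that $b\geqslant\frac{10}3$. In row $29$, this follows from $b\geqslant n=5$. In row $24$, we know that $b\geqslant3$, which means that $t\geqslant\frac{26}9$. For $x>0$, one has $S(-x)<1/x$ and $\sqrt x<S(x)<\sqrt x+\frac1{2x}$. Since $\frac{\sqrt3}2-\frac{\sqrt2}3<0.395$, we obtain
$$
G_f(t)=\frac56S(-t)-1-\frac13S(2t)+\frac12S(3t)<\frac{11}{12t}+0.395\sqrt t-1.
$$
The right hand side is a convex function of $\sqrt t$. It is less than $-0.011$ for $t=\frac{26}9$, and less than $-0.003$ for $t=\frac{10}3$. Since $G_f(t)=0$, we conclude that $b>t>\frac{10}3$. Now apply Lemma~\ref{lemma:criterion}.
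\end{proof}

\begin{lemma}
\label{lemma:stable}
Each surface in rows $34$, $32$, $30$, $26$, $20$, $6$ has a $t$-soliton with $t>0$.
\end{lemma}

\begin{proof}
In rows $34$ and $6$, we have $f=k\tau_2$, so that $t=\frac74$ is balanced by \eqref{eq:tau}. In the other four rows, we have $\int uf\,du>0$, so that $G_f(t)<0$ for small $t>0$. In rows $32$, $30$, $26$, $20$, the function $G_f(t)$ equals
\begin{gather*}
2S(-t)-3+S(t)+tS'(t),\qquad S(-t)-1-\tfrac12S(t)+\tfrac12S(3t),\\
S(-t)-1-S(t)+S(2t),\qquad S(-t)-1+tS'(t),
\end{gather*}
respectively. Each of these tends to $+\infty$ as $t\to+\infty$. Hence a balanced $t$ exists in all six rows.

In rows $34$ and $32$, every $I_p$ equals $\EE u_+$ or $3\EE u_+$. In the other rows, only $p_2$ and $p_3$ are admissible, and for these points $I_p\geqslant\EE\big(u_+-\frac12(u-1)_+\big)>0$. So Lemma~\ref{lemma:criterion} applies.
\end{proof}

The last row is the cubic surface of type $\A_4\A_1$. Here the margin is small.

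\begin{lemma}
\label{lemma:cubic}
The surface in row $15$ has a $t$-soliton with $t>0$.
\end{lemma}

\begin{proof}
We have $k=\frac56$ and
$$
G_f(t)=\frac56S(-t)-1-\frac12S(t)+\frac23S(2t).
$$
The function $f-k\tau_2$ is non-negative, non-zero and supported in $[0,2]$. So $G_f(\frac74)<0$ by \eqref{eq:GN} and \eqref{eq:tau}. On the other hand, we have $S(-\frac{26}9)=\frac13$, $\sigma(1.86)>\frac{26}9$ and $\sigma(2.48)<\frac{52}9$, so that
$$
G_f\Big(\frac{26}9\Big)>\frac5{18}-1-\frac{1.86}2+\frac{2\cdot2.48}3=\frac1{900}>0.
$$
Thus there is a balanced $t$ between $\frac74$ and $\frac{26}9$. For this $t$, we have $2<b<3$.

The admissible points are $p_2$ and $p_3$, and
$$
I_{p_2}=\EE\Big(u_+-\frac12(u-1)_+\Big)+\frac16>0,\qquad I_{p_3}\geqslant\EE u_+-\frac16.
$$
So it remains to show that $\EE u_+>\frac16$. Put $s=S(t)$. Then $s>\frac32$, because $\sigma(\frac32)<\frac74$. It follows that
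$$
2\sigma(s)-\sigma\Big(\frac{5s}4\Big)=\frac{7s^2}{16}-\frac6{5s}>0,
$$
which gives $S(2t)>\frac54s$. Therefore
$$
N_f(t)=\frac{5b}6-1-\frac1{2s}+\frac2{3S(2t)}<\frac{5b}6-1+\frac1{45}.
$$
By Lemma~\ref{lemma:mean}, the inequality $\EE u_+>\frac16$ will follow from
$$
30(b-1)^2-(5b-6)(b^2+b+1)>\frac2{15}(b^2+b+1).
$$
The right hand side is less than $2$, since $b<3$. The left hand side equals
$$
2+(b-2)(-5b^2+21b-17),
$$
which is greater than $2$ for $2<b<3$.
\end{proof}

Proposition~\ref{proposition:non-toric} follows from Lemmas~\ref{lemma:criterion}, \ref{lemma:ab}, \ref{lemma:unstable}, \ref{lemma:stable} and~\ref{lemma:cubic}. Together with Proposition~\ref{proposition:toric} and Corollary~\ref{corollary:uniqueness}, it proves Main Theorem.

\section{Final Table}
\label{section:table}

The table lists the surfaces with at worst Du Val singularities that carry a strictly Hermitian Einstein metric. The first eight are toric. Each row describes a single surface up to isomorphism. The last column gives its number in \cite[Big Table]{CheltsovProkhorov}, from which the number of lines and the group $\Aut^0(X)$ are taken.

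\medskip
\begin{center}\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $K_X^2$ & $b_2(X)$ & singularities & lines & $\Aut^0(X)$ & No.\ in \cite{CheltsovProkhorov}\\
\hline\hline
$1^\circ$ & $8$ & $2$ & smooth & $1$ & $\Ga^2\rtimes\mathrm{GL}_2(\CC)$ & $51$\\
\hline
$2^\circ$ & $7$ & $3$ & smooth & $3$ & $\BB_2\times\BB_2$ & $49$\\
\hline
$3^\circ$ & $7$ & $2$ & $\A_1$ & $2$ & $\BB_3$ & $48$\\
\hline
$4^\circ$ & $6$ & $3$ & $\A_1$ & $4$ & $\BB_2\times\Gm$ & $46$\\
\hline
$5^\circ$ & $6$ & $2$ & $2\A_1$ & $2$ & $\BB_2\times\BB_2$ & $44$\\
\hline
$6^\circ$ & $5$ & $3$ & $2\A_1$ & $5$ & $\Gm^2$ & $40$\\
\hline
$7^\circ$ & $5$ & $2$ & $\A_2\A_1$ & $3$ & $\BB_2\times\Gm$ & $38$\\
\hline
$8^\circ$ & $4$ & $2$ & $\A_22\A_1$ & $4$ & $\Gm^2$ & $29$\\
\hline\hline
$9^\circ$ & $6$ & $3$ & $\A_1$ & $3$ & $\Ga^2\rtimes\Gm$ & $45$\\
\hline
$10^\circ$ & $5$ & $4$ & $\A_1$ & $7$ & $\Gm$ & $41$\\
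\hline
$11^\circ$ & $5$ & $2$ & $\A_3$ & $2$ & $\Ga^2\rtimes\Gm$ & $37$\\
\hline
$12^\circ$ & $4$ & $3$ & $\A_3$ & $5$ & $\Gm$ & $32$\\
\hline
$13^\circ$ & $3$ & $2$ & $\A_32\A_1$ & $5$ & $\Gm$ & $20$\\
\hline
$14^\circ$ & $3$ & $2$ & $\A_4\A_1$ & $4$ & $\Gm$ & $19$\\
\hline
$15^\circ$ & $2$ & $1$ & $\A_5\A_2$ & $3$ & $\Gm$ & $8$\\
\hline
\end{tabular}
\end{center}

\appendix

\section{Smoothness of solitons}
\label{section:appendix}

We show here that the weak solutions provided by \cite{HanLi} are smooth orbifold metrics. The argument adapts the usual estimates of Aubin, Yau and P\u{a}un \cite{Paun} to the weighted equation (cf.~\cite{BBEGZ,HanLi}).

Let $X$ be a Du Val del Pezzo surface, and let $JV\in\operatorname{Lie}T_c$. All functions below are $T_c$-invariant. Fix an invariant volume form $\Omega_0$ with $\omega_0=\Ric\Omega_0>0$. For a smooth function $\psi$, put
$$
\omega_\psi=\omega_0+\ddb\psi,\qquad \mu_\psi=-\tfrac12\dv_{\Omega_0}V+\tfrac12V\psi,\qquad \MA(\psi)=v(\mu_\psi)\,\omega_\psi^2.
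$$
If $\omega_\psi\geqslant0$, then the moment map $\mu_\psi$ takes values in a fixed segment, so that $V\psi$ and $\log v(\mu_\psi)$ are uniformly bounded. The operator $\MA$ extends to $\omega_0$-plurisubharmonic functions of finite energy, and the extension is continuous along decreasing sequences \cite{BWN,HanLi}. A \emph{weak soliton} is a solution of finite energy of the equation $\MA(\varphi)=e^{-\varphi}\Omega_0$.

\begin{lemma}
\label{lemma:auxiliary}
Let $F$ be a smooth function with $|F|+|VF|\leqslant C_0$ and $\ddb F\geqslant-C_0\omega_0$. Then the equation
$$
\MA(\psi)=e^{\psi-F}\omega_0^2
$$
has a smooth solution such that $|\psi|\leqslant C$ and $0<\omega_\psi\leqslant C\omega_0$, where $C$ depends on $F$ only through $C_0$.
\end{lemma}

\begin{proof}
We first prove the estimates for a smooth solution. The bound on $|\psi|$ follows from the maximum principle. Write $\mu=\mu_\psi$, $\ell=\log v$, $\tau=\tr_{\omega_0}\omega_\psi$ and $\tau'=\tr_{\omega_\psi}\omega_0$, and consider the operators
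$$
\square=\tr_{\omega_0}\ddb,\qquad L=\tr_{\omega_\psi}\ddb+\tfrac12\ell'(\mu)V.
$$
Note that $V\mu=|d\mu|^2_{\omega_\psi}\geqslant0$. Taking the Lie derivative of the equation along $V$, we get
$$
2L\mu=V(\psi-F)+\dv_{\omega_0^2}V,
$$
which is bounded. Therefore
$$
L(\mu^2)\geqslant V\mu-C,\qquad L(-\psi)\geqslant\tau'-C.
$$
The Aubin--Yau inequality gives
$$
\tr_{\omega_\psi}\ddb\log\tau\geqslant\tau^{-1}\,\square\big(\psi-F-\ell(\mu)\big)-C\tau'.
$$
Since $\mathcal L_V\omega_\psi=2\ddb\mu$, we have $|2\square\mu-V\tau|\leqslant C\tau$. We also have $|d\mu|^2_{\omega_0}\leqslant\tau\,V\mu$. Finally, the inequality $C_0\omega_0+\ddb F\geqslant0$ implies that $\tau^{-1}\square F\leqslant C_0\tau'+\tr_{\omega_\psi}\ddb F$. Putting these together, we obtain
$$
L(\log\tau+F)\geqslant-C(V\mu+\tau'+1).
$$
Hence, for a large constant $A$, we have
$$
L\big(\log\tau+F+A\mu^2-A\psi\big)\geqslant\tau'-C.
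$$
So $\tau'$ is bounded at a maximum of the function in brackets. Then $\tau=\tau'\,\omega_\psi^2/\omega_0^2$ is bounded at this point, and hence everywhere.

These estimates bound $\psi$ in $C^{1,\alpha}$, so that $\omega_\psi^2/\omega_0^2$ is bounded in $C^\alpha$. Applying \cite{Wang} and the Schauder estimates in orbifold charts, we get bounds on all higher derivatives, depending on $F$. The linearized operator $L-1$ is invertible. So the continuity method applies along the segment that joins $F$ to $-\ell(\mu_0)$, for which $\psi=0$ is a solution.
\end{proof}

\begin{lemma}
\label{lemma:regularity}
Every weak soliton $\varphi$ is smooth, and $\omega_\varphi>0$.
\end{lemma}

\begin{proof}
We have $\omega_\varphi^2\leqslant Ce^{-\varphi}\Omega_0$, and $e^{-\varphi}\in L^p$ for all $p$ by \cite{BBEGZ}. Hence $\varphi$ is continuous \cite{EGZ,CGZ}. By \cite{CGZ} and averaging over $T_c$, it is the limit of a decreasing sequence of smooth invariant functions $\varphi_j$ with $\omega_{\varphi_j}\geqslant0$. The convergence is uniform by Dini's theorem. Using Lemma~\ref{lemma:auxiliary}, solve
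$$
\MA(\psi_j)=e^{\psi_j-2\varphi_j}\Omega_0.
$$
The constant $C_0$ does not depend on $j$. So, after passing to a subsequence, the functions $\psi_j$ converge uniformly to a function $\psi$ with bounded Laplacian.

Differentiating $\MA$ along the segment from $\psi_j$ to $\varphi_j$ and integrating by parts, we get
$$
\int_X(\varphi_j-\psi_j)\big(\MA(\psi_j)-\MA(\varphi_j)\big)\geqslant0.
$$
In the limit, this becomes
$$
\int_X(\varphi-\psi)\big(e^{\psi-\varphi}-1\big)e^{-\varphi}\Omega_0\geqslant0.
$$
The integrand is negative wherever $\varphi\ne\psi$. Thus $\varphi=\psi$ has bounded Laplacian, and $\omega_\varphi^2$ has a positive Hölder continuous density. Then $\varphi$ is of class $C^{2,\alpha}$ in orbifold charts by \cite{Wang}, and it is smooth by the Schauder estimates.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
V.~Apostolov, D.~Calderbank, \emph{The CR geometry of weighted extremal Kähler and Sasaki metrics}, Math. Ann. \textbf{379} (2021).

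\bibitem{ACG}
V.~Apostolov, D.~Calderbank, P.~Gauduchon, \emph{Ambitoric geometry II: extremal toric surfaces and Einstein $4$-orbifolds}, Ann. Sci. Éc. Norm. Supér. \textbf{48} (2015).

\bibitem{AG}
V.~Apostolov, P.~Gauduchon, \emph{The Riemannian Goldberg--Sachs theorem}, Internat. J. Math. \textbf{8} (1997).

\bibitem{AJL}
V.~Apostolov, S.~Jubert, A.~Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal Kähler and Sasaki metrics}, arXiv:2104.09709.

\bibitem{BermanBerndtsson}
R.~Berman, B.~Berndtsson, \emph{Real Monge--Ampère equations and Kähler--Ricci solitons on toric log Fano varieties}, Ann. Fac. Sci. Toulouse Math. \textbf{22} (2013).

\bibitem{BBEGZ}
R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Kähler--Einstein metrics and the Kähler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem{BWN}
R.~Berman, D.~Witt Nyström, \emph{Complex optimal transport and the pluripotential theory of Kähler--Ricci solitons}, arXiv:1401.8264.

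\bibitem{Boyer}
C.~Boyer, \emph{Conformal duality and compact complex surfaces}, Math. Ann. \textbf{274} (1986).

\bibitem{Bryant}
R.~Bryant, \emph{Bochner--Kähler metrics}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{CableSuess}
J.~Cable, H.~Süß, \emph{On the classification of Kähler--Ricci solitons on Gorenstein del Pezzo surfaces}, Eur. J. Math. \textbf{4} (2018); arXiv:1705.02920.

\bibitem{Calabi}
E.~Calabi, \emph{Extremal Kähler metrics II}, in: Differential geometry and complex analysis, Springer, 1985.

\bibitem{CheltsovProkhorov}
I.~Cheltsov, Yu.~Prokhorov, \emph{Del Pezzo surfaces with infinite automorphism groups}, Algebr. Geom. \textbf{8} (2021).

\bibitem{CLW}
X.~Chen, C.~LeBrun, B.~Weber, \emph{On conformally Kähler, Einstein manifolds}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{CGZ}
D.~Coman, V.~Guedj, A.~Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. \textbf{676} (2013).

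\bibitem{Derdzinski}
A.~Derdziński, \emph{Self-dual Kähler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983).

\bibitem{Donaldson}
S.~Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002).

\bibitem{EGZ}
P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular Kähler--Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{HanLi}
J.~Han, C.~Li, \emph{On the Yau--Tian--Donaldson conjecture for generalized Kähler--Ricci soliton equations}, Comm. Pure Appl. Math. \textbf{76} (2023); arXiv:2006.00903.

\bibitem{Huggenberger}
E.~Huggenberger, \emph{Fano varieties with torus action of complexity one}, Ph.D. thesis, Tübingen, 2013.

\bibitem{IltenSuess}
N.~Ilten, H.~Süß, \emph{K-stability for Fano manifolds with torus action of complexity $1$}, Duke Math. J. \textbf{166} (2017).

\bibitem{LeBrun97}
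C.~LeBrun, \emph{Einstein metrics on complex surfaces}, in: Geometry and physics (Aarhus, 1995), Dekker, 1997; arXiv:dg-ga/9506012.

\bibitem{LeBrun12}
C.~LeBrun, \emph{On Einstein, Hermitian $4$-manifolds}, J. Differential Geom. \textbf{90} (2012).

\bibitem{LeBrunOzuch}
C.~LeBrun, T.~Ozuch, \emph{Desingularizations of conformally Kähler, Einstein orbifolds}, arXiv:2601.19215.

\bibitem{CLi}
C.~Li, \emph{Notes on weighted Kähler--Ricci solitons and application to Ricci-flat Kähler cone metrics}, arXiv:2107.02088.

\bibitem{MLi}
M.~Li, \emph{On $4$-dimensional Ricci-flat ALE manifolds}, arXiv:2304.01609.

\bibitem{LiLiu}
M.~Li, H.~Liu, \emph{Poincaré--Einstein $4$-manifolds with conformally Kähler geometry}, preprint, 2025.

\bibitem{Modica}
L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem{OSS}
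Y.~Odaka, C.~Spotti, S.~Sun, \emph{Compact moduli spaces of del Pezzo surfaces and Kähler--Einstein metrics}, J. Differential Geom. \textbf{102} (2016).

\bibitem{Page}
D.~Page, \emph{A compact rotating gravitational instanton}, Phys. Lett. B \textbf{79} (1978).

\bibitem{Paun}
M.~P\u{a}un, \emph{Regularity properties of the degenerate Monge--Ampère equations on compact Kähler manifolds}, Chin. Ann. Math. Ser. B \textbf{29} (2008).

\bibitem{Tod}
P.~Tod, \emph{One-sided type-D Ricci-flat metrics}, preprint, 2020.

\bibitem{Wang}
Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Ampère equations}, Math. Res. Lett. \textbf{19} (2012).

\end{thebibliography}

\end{document}
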